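\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\e}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cat}{{\rm CAT(0)}}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Non-positive sectional curvature and residual finiteness]
{HNN-extensions of $\Z^2$: non-positive sectional curvature and residual finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We realize an HNN-extension of $\Z^2$, whose stable letters preserve lengths but not divisibility, as the fundamental group of a compact Riemannian $5$-manifold with non-positive sectional curvature and convex boundary. From it we obtain, in every dimension at least five, closed Riemannian manifolds of non-positive sectional curvature whose fundamental groups are not residually finite.
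\end{abstract}

\maketitle

\section{Introduction}

Malcev proved in 1940 that finitely generated linear groups are residually finite \cite{Mal}, and this applies to the fundamental groups of closed locally symmetric spaces. It is a long-standing folklore question whether the fundamental group of every closed Riemannian manifold of non-positive sectional curvature is residually finite. The answer is positive in dimension three, by work of Hempel \cite{Hem} and geometrization. Lafont and Ruffoni \cite{LR} showed that it is also positive for many manifolds obtained by hyperbolization.

Several neighbouring questions have negative answers. Mess \cite{Mess} found closed aspherical manifolds with non-residually finite fundamental groups. Wise \cite{Wise} and Burger and Mozes \cite{BM} found non-residually finite \cat{} groups, and a construction of Hu \cite{Hu} places such groups inside the fundamental groups of closed manifolds with piecewise Euclidean, locally \cat{} metrics. A non-residually finite hyperbolic group has recently been announced in \cite{OAI}. These results do not supply a Riemannian metric, and the difference is a real one: there are closed locally \cat{} manifolds that are not homotopy equivalent to any non-positively curved Riemannian manifold \cite{DJL}. We answer the Riemannian question in the negative.

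\begin{thm}\label{thm:main}
For every $n\ge5$ there is a closed connected smooth Riemannian $n$-manifold $M$ of non-positive sectional curvature such that $\pi_1(M)$ is not residually finite. Moreover, all sectional curvatures are negative on some non-empty open subset of $M$.
\end{thm}

In particular $\pi_1(M)$ is not linear, and some closed geodesic of $M$ lifts to a closed curve in every finite cover. Thus the injectivity radius cannot be made large by passing to finite covers.

The group we use resembles the groups of Leary and Minasyan \cite{LM}, who glue a flat torus to itself by an isometry that does not respect the lattice. Curvature only notices that the gluing is isometric, whereas finite quotients notice that it changes divisibility. In their group $G_{1,2}$ the stable letter acts on the Euclidean plane as the rotation $A$ through $\arccos(1/4)$, and residual finiteness fails because
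\begin{equation}\label{eq:LM}
2A+2A^{-1}=I
\end{equation}
(see \cite[Section 10]{LM}). The group $G_{1,2}$ is an irreducible lattice acting on the product of a plane and a tree, and by a theorem of Eberlein \cite{Eb} such lattices have no direct Riemannian counterpart. In the group we use, each identification is along a single line only.

Take a non-zero vector $c$ and put $a=A(2c)$ and $b=A^{-1}(2c)$. Then $a$, $b$ and $2c$ have the same length, and $a+b=c$ by \eqref{eq:LM}. Giving each of the two identifications its own stable letter, we obtain
\[
W=\langle a,b,s,t\,\|\,[a,b]=1,\ \ s(ab)^2s^{-1}=a,\ \ t(ab)^2t^{-1}=b\rangle .
\]
This group is older than $G_{1,2}$: it is Wise's non-Hopfian \cat{} group \cite{Wise}. What is new here is the following Riemannian model for it.

\begin{thm}\label{thm:domain}
There is a compact connected Riemannian $5$-manifold $N$, with non-positive sectional curvature and convex boundary, such that $\pi_1(N)\cong W$. The metric extends with non-positive curvature to an open manifold containing $N$. The boundary is connected, and $\pi_1(\partial N)\to\pi_1(N)$ is an isomorphism.
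\end{thm}

The proof is explicit. We first put a metric on an $\R^3$-bundle over the flat torus, in which each of $a$, $b$ and $2c$ has its own family of parallel closed geodesics running off to infinity. Far along each family the metric approaches a warped product of $\HH^4$ and a circle. We then join the families by long tubes. The closed geodesics at the two ends of a tube may have different normal holonomy, and we let this holonomy rotate slowly along the tube. The principle that a slightly curved normal connection is compatible with non-positive curvature is due to Anderson \cite{And}. To pass from $N$ to a closed manifold we use Ontaneda's Riemannian hyperbolization \cite{On}, in the form stated as Theorem~\ref{thm:ontaneda}.

Section~\ref{sec:background} collects the results that we quote. Section~\ref{sec:torus} constructs the metric around the torus. Section~\ref{sec:model} studies the warped products and shows that their non-positive curvature survives certain perturbations. Section~\ref{sec:joining} proves Theorem~\ref{thm:domain}, and Section~\ref{sec:closing} embeds $N$ in closed manifolds. Section~\ref{sec:rf} contains the group theory and completes the proof of Theorem~\ref{thm:main}. Some questions are listed in Section~\ref{sec:questions}.

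\section{Background and notation}\label{sec:background}

\subsection{Curvature and convexity}
All manifolds and metrics are smooth, and $S^1=\R/\Z$. We write $K$ for sectional curvature and $\mathcal R(X,X')=K(X,X')\,|X\wedge X'|^2$. If $X,X'$ have constant coefficients in some chart and $\Gamma(X,X')=\nabla_XX'$, then
\begin{equation}\label{eq:curv}
\begin{split}
\mathcal R(X,X')={}&-\tfrac12\bigl(\partial_X^2\,g(X',X')+\partial_{X'}^2\,g(X,X)-2\,\partial_X\partial_{X'}\,g(X,X')\bigr)\\
&+|\Gamma(X,X')|^2-\langle\Gamma(X,X),\Gamma(X',X')\rangle .
\end{split}
\end{equation}

For a domain with outward unit normal $\nu$ we put $\II(X,X)=\langle\nabla_X\nu,X\rangle$, and we call the boundary \emph{convex} where $\II\ge0$.

\begin{defn}
A \emph{convex domain} is a compact connected submanifold of codimension zero, with non-empty smooth convex boundary, in a Riemannian manifold without boundary that has $K\le0$. The ambient manifold need not be complete.
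\end{defn}

We use the hyperboloid model $\HH^m=\{y_0^2=1+y_1^2+\dots+y_m^2,\ y_0>0\}$. Each coordinate function satisfies $\Hess y_i=y_i\,g_{\HH^m}$, and for $i,j\ge1$ we have
\begin{equation}\label{eq:hyp}
\langle\nabla y_i,\nabla y_j\rangle=\delta_{ij}+y_iy_j,\qquad
\langle\nabla y_0,\nabla y_i\rangle=y_0y_i .
\end{equation}

The conditions $K\le0$ and $\II\ge0$ are not open. The next observation will replace openness. Distances and norms in it refer to a fixed complete auxiliary metric.

\begin{lemma}\label{lem:taylor}
Let $Z$ be a closed submanifold of a manifold $E$, let $C'$ be a compact neighbourhood of a compact set $C\subseteq E$, and let $k>0$. There is $\e>0$ with the following property. Suppose that $\Phi_0$ and $\Phi$ are smooth functions near $C'$ that vanish on $Z$ together with their differentials. If $\Phi_0\ge k\,d(\cdot,Z)^2$ on $C$ and $\|\Phi-\Phi_0\|_{C^2(C')}<\e$, then $\Phi\ge0$ on $C$.
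\end{lemma}

\begin{proof}
There is a constant $k'$, depending only on $C$, $C'$ and $Z$, such that $|\Phi-\Phi_0|\le k'\e\,d(\cdot,Z)^2$ on $C$. Close to $Z$ this is Taylor's theorem along a shortest path to $Z$, and elsewhere $d(\cdot,Z)$ is bounded below. Take $\e=k/k'$.
\end{proof}

\subsection{Riemannian hyperbolization}

\begin{thm}[Ontaneda]\label{thm:ontaneda}
Let $(B,g_B)$ be a closed connected Riemannian manifold of dimension at least $4$. Suppose that $B$ bounds a compact smooth manifold and that the Whitehead group of $\pi_1(B)$ is trivial. For every $R$ there exist $R'\ge R$ and a compact connected Riemannian manifold $X$ of negative sectional curvature, in which $\partial X$ has a collar isometric to
\[
\bigl([R',R'+1)\times B,\ d\tau^2+e^{2\tau}g_B\bigr),\qquad \partial X=\{R'\}\times B .
\]
\end{thm}

This is what is constructed in the proof of \cite[Theorem A]{On}, before a cusp is attached. One cones off the boundary of a manifold bounded by $B$, applies the strict hyperbolization of Charney and Davis \cite{CD} with large pieces, and smooths the metric away from the cone point. Then $X$ is the complement of a neighbourhood of that point. In Theorem~A the manifold $B$ is almost flat, but this is needed only to continue the collar inwards as a cusp. See \cite{Bel}, where the construction is applied to manifolds $B$ that are not almost flat.

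We shall also use the theorem of Bartels and L\"uck \cite{BL} that a torsion-free group acting properly and cocompactly by isometries on a finite-dimensional \cat{} space has trivial Whitehead group.

\section{A flat torus with three singular directions}\label{sec:torus}

In this section and the next two we write $L=\Z a\oplus\Z b$ additively, and we put $c=a+b$ and $V=L\otimes\R$. Let $Q_0$ be the inner product on $V$ with $Q_0(a,a)=Q_0(b,b)=1$ and $Q_0(a,b)=-7/8$. Then
\[
z_1=a,\qquad z_2=b,\qquad z_3=2c
\]
are unit vectors. Define linear forms $\lambda_1,\lambda_2,\lambda_3$ on $V$ by
\[
\lambda_1(a)=\lambda_2(b)=0,\qquad \lambda_1(b)=\lambda_2(a)=\kappa,\qquad \lambda_3=\lambda_2-\lambda_1 .
\]
Here $\kappa>0$ is fixed so small that $12\lambda_i^2\le Q_0$, as quadratic forms, for each $i$. Note that $\lambda_i(L)=\kappa\Z$, that $\lambda_i(z_i)=0$, and that
\begin{equation}\label{eq:delta}
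\lambda_j(z_i)^2=\delta_i\quad\text{for } j\ne i,\qquad\text{where }\delta_1=\delta_2=\kappa^2,\ \ \delta_3=4\kappa^2 .
\end{equation}
Give $\HH^3\times V$ the metric
\[
g_J=g_{\HH^3}+Q_y,\qquad Q_y=Q_0+y_1^2\lambda_1^2+y_2^2\lambda_2^2+y_3^2\lambda_3^2 .
\]

\begin{prop}\label{prop:junction}
The metric $g_J$ has $K\le0$, and the function $y_0$ is convex for $g_J$.
\end{prop}

\begin{proof}
Use normal coordinates at a point $y\in\HH^3$ and linear coordinates on $V$. Let $X=(n,v)$ and $X'=(n',v')$, where $n,n'\in T_y\HH^3$ and $v,v'\in V$. Write $n_i=dy_i(n)$ and $v_i=\lambda_i(v)$, and similarly with primes. Put
\begin{gather*}
\xi_i=v_i'\,n-v_i\,n',\qquad d_i=dy_i(\xi_i),\\
\Delta_{ij}=y_iy_j(v_iv_j'-v_jv_i'),\qquad E_{ij}=n_in_j'-n_jn_i' .
\end{gather*}
We measure linear forms on $V$ with the inner product dual to $Q_y$, and we set $G_{ij}=\langle\lambda_i,\lambda_j\rangle$.

Since $\Hess(y_i^2)=2\,dy_i\otimes dy_i+2y_i^2g_{\HH^3}$, the first line of \eqref{eq:curv} equals
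\begin{equation}\label{eq:t1}
-|n\wedge n'|^2-\sum_i\bigl(d_i^2+y_i^2|\xi_i|^2\bigr).
\end{equation}
The $\HH^3$-component of $\Gamma(X,X')$ is $-\sum_i y_iv_iv_i'\,\nabla y_i$. By \eqref{eq:hyp}, these components contribute
\begin{equation}\label{eq:t2}
\sum_{i\ne j}y_i^2y_j^2\bigl(v_iv_i'v_jv_j'-v_i^2v_j'^2\bigr)=-\sum_{i<j}\Delta_{ij}^2
\end{equation}
to the second line. The $V$-component of $\Gamma(X,X')$ is dual to $\sum_i y_i(n_iv_i'+n_i'v_i)\lambda_i$. These components contribute
\begin{equation}\label{eq:t3}
\begin{split}
\sum_{i,j}y_iy_jG_{ij}\bigl((n_iv_i'+n_i'v_i)&(n_jv_j'+n_j'v_j)-4n_iv_in_j'v_j'\bigr)\\
&=\Bigl|\sum_i d_iy_i\lambda_i\Bigr|^2-4\sum_{i<j}G_{ij}E_{ij}\Delta_{ij}.
\end{split}
\end{equation}

As $Q_y\ge\sum y_i^2\lambda_i^2$, the Cauchy--Schwarz inequality gives $|\sum d_iy_i\lambda_i|^2\le\sum d_i^2$. As $Q_y\ge(12+y_i^2)\lambda_i^2$, we have $G_{ii}\le(12+y_i^2)^{-1}$. Also $|dy_i\wedge dy_j|^2=1+y_i^2+y_j^2$ for $i\ne j$, by \eqref{eq:hyp}. Hence
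\[
G_{ij}^2E_{ij}^2\le\frac{1+y_i^2+y_j^2}{(12+y_i^2)(12+y_j^2)}\,|n\wedge n'|^2\le\frac1{12}\,|n\wedge n'|^2 .
\]
Let $\Delta=(\sum_{i<j}\Delta_{ij}^2)^{1/2}$, so that $\sum_{i<j}|\Delta_{ij}|\le\sqrt3\,\Delta$. Adding \eqref{eq:t1}, \eqref{eq:t2} and \eqref{eq:t3}, we find
\[
\mathcal R(X,X')\le-|n\wedge n'|^2-\Delta^2+2\,|n\wedge n'|\,\Delta\le0 .
\]
Finally, the formula for the $\HH^3$-component of $\Gamma$ and \eqref{eq:hyp} show that
\[
\Hess y_0(X,X)=y_0\Bigl(|n|^2+\sum_i y_i^2v_i^2\Bigr)\ge0.\qedhere
\]
\end{proof}

Let $\chi:L\to\{\pm1\}$ be the homomorphism with $\chi(a)=-1$ and $\chi(b)=1$. The formula
\[
l\cdot(y_0,y_1,y_2,y_3;\,x)=(y_0,\,y_1,\,\chi(l)y_2,\,\chi(l)y_3;\ x+l)
\]
defines a free, properly discontinuous, isometric action of $L$ on $\HH^3\times V$. We denote the quotient by $J$. The element $z_i$ fixes the coordinate $y_i$ and rotates the other two of $y_1,y_2,y_3$ through the angle $\beta_i$, where
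\begin{equation}\label{eq:beta}
\beta_1=\pi,\qquad\beta_2=\beta_3=0 .
\end{equation}
It will be important that $c$ changes the sign of $y_3$.

\section{The model along a singular direction}\label{sec:model}

\subsection{Coordinates on $\HH^4$}
Write the points of $\HH^4$ as $(X_0,X_1,X_2,w)$ with $w\in\R^2$, and let $Y=\{w=0\}\cong\HH^2$. Every point of $\HH^4$ has the form $(\sqrt{1+|w|^2}\,\hat y,\,w)$ for a unique $\hat y\in Y$, so $\HH^4=Y\times\R^2$. On $Y$ we use the coordinates $(p,q)$ defined by $X_0+X_1=e^p$ and $X_2=qe^p$. In them the metric of $Y$ is $g_Y=dp^2+e^{2p}dq^2$.

Let $\gamma\subset Y$ be the geodesic $\{X_2=0,\ w=0\}$. Let $r$ be the distance to $\gamma$ and let $\zeta$ be the arc length parameter of the nearest point of $\gamma$. Thus
\[
X_0=\cosh r\cosh\zeta,\qquad X_1=\cosh r\sinh\zeta,\qquad X_2^2+|w|^2=\sinh^2r .
\]
We shall need the horoball
\[
\cH=\{X_0+X_1\le1\}=\{e^p\sqrt{1+|w|^2}\le1\}=\{e^\zeta\cosh r\le1\}.
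\]

\begin{lemma}\label{lem:omega}
There is a smooth function $\varrho:\R\to(0,\infty)$ such that the domain $\Omega=\{r\le\varrho(\zeta)\}$ agrees with $\cH$ where $\zeta\le-1$, agrees with the tube $\{\sinh r\le1\}$ where $\zeta\ge1$, and has positive definite second fundamental form.
\end{lemma}

\begin{proof}
In the Klein model $\gamma$ is a diameter of the unit ball, with coordinate $\mu=\tanh\zeta$. The squared Euclidean distance from this diameter is $D=(1-\mu^2)\tanh^2r$. The horoball is $\{D\le-2\mu(1+\mu)\}$ and the tube is $\{D\le(1-\mu^2)/2\}$. The function
\[
F_0(\mu)=\begin{cases}-2\mu(1+\mu),&-1<\mu\le-1/2,\\ 1/2,&-1/2\le\mu\le0,\\ (1-\mu^2)/2,&0\le\mu<1\end{cases}
\]
is $C^1$ and concave, and $0<F_0<1-\mu^2$.

Approximate $F_0''$ in $L^1$ by a smooth negative function that agrees with it outside $(-3/4,1/4)$. After a small correction on $(0,1/4)$, where $F_0''=-1$, the two functions have the same integrals against $1$ and against $\mu$. Integrating twice gives a smooth $F$ with $F''<0$ and $0<F<1-\mu^2$, which equals $F_0$ outside $(-3/4,1/4)$.

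Put $\Omega=\{D\le F(\mu)\}$. Since $\tanh1>3/4$, it agrees with the horoball and the tube where required. Since $(\sqrt F)''<0$, its Euclidean second fundamental form is positive definite. The same then holds for the hyperbolic one, because the two metrics have the same unparametrized geodesics.
\end{proof}

\subsection{Admissible metrics}
Let $\cU=\HH^4\times S^1$, with coordinate $\sigma$ on the circle, and let $P=Y\times S^1$. Write $w=\sinh\rho\,(\cos\theta,\sin\theta)$. For $(\beta,\delta)$ in the rectangle $\Pi=[0,\pi]\times[\kappa^2,4\kappa^2]$ define
\begin{equation}\label{eq:model}
g_{\beta,\delta}=d\rho^2+\sinh^2\!\rho\,(d\theta+\beta\,d\sigma)^2+\cosh^2\!\rho\;g_Y+(1+\delta\sinh^2\!\rho)\,d\sigma^2 .
\end{equation}
This is a smooth metric on $\cU$, because $\sinh^2\!\rho\,d\theta=w_1dw_2-w_2dw_1$. The same is true if $\beta$ and $\delta$ are smooth functions on $Y$.

\begin{defn}
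Let $\iota$ be the involution $w\mapsto-w$ of $\cU$. A metric on an $\iota$-invariant open subset of $\cU$ is \emph{admissible} if it is $\iota$-invariant and its restriction to $P$ is a product $g_Y'+d\sigma^2$, where $g'_Y$ is any metric on the relevant part of $Y$.
\end{defn}

The metrics \eqref{eq:model} are admissible, even when $\beta$ and $\delta$ are functions on $Y$.

\begin{prop}\label{prop:stable}
Let $C'$ be a compact neighbourhood of a compact set $C\subset\cU$. There is $\e>0$ such that the following holds. If an admissible metric $g$ is $\e$-close in $C^4(C')$ to $g_{\beta,\delta}$, for some constant $(\beta,\delta)\in\Pi$, then
\begin{enumerate}
\item $g$ has $K\le0$ on $C$;
\item the boundary of $\Omega\times S^1$ is convex for $g$ at each of its points in $C$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Regard the curvature $K_g$ as a function on the bundle $\mathrm{Gr}_2(T\cU)$ of tangent planes. Let $Z$ be the submanifold of planes that are tangent to $P$ and contain $\partial_\sigma$.

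We claim that $K_g$ and $dK_g$ vanish on $Z$ whenever $g$ is admissible. The fixed set $P$ of $\iota$ is totally geodesic, and its metric is a product. So on $\mathrm{Gr}_2(TP)$ the function $K_g$ is the curvature of $g'_Y$ multiplied by the square of the $\partial_\sigma$-component of the unit normal of the plane in $TP$. This vanishes on $Z$ together with its first derivatives. At a point of $\mathrm{Gr}_2(TP)$, the tangent space to $\mathrm{Gr}_2(TP)$ is the $(+1)$-eigenspace of $\iota$. As $K_g$ is $\iota$-invariant, $dK_g$ vanishes on the $(-1)$-eigenspace. The claim follows.

Next we estimate the curvature of $g_{\beta,\delta}$. The substitution $\theta\mapsto\theta+\beta\sigma$ identifies this metric locally with the warped product
\[
g_{\HH^4}+f^2d\sigma^2,\qquad f^2=1+\delta|w|^2 ,
\]
and it preserves $P$, $Z$ and $\Omega\times S^1$. Let $e$ be the unit vector along the fibre of the warped product. Every plane has an orthonormal basis of the form $m$, $\cos\alpha\,e+\sin\alpha\,n$, where $m,n$ are orthonormal vectors tangent to $\HH^4$. By the formula of Bishop and O'Neill \cite{BO}, its curvature is
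\[
-\sin^2\alpha-\cos^2\alpha\,\frac{\Hess f(m,m)}{f}.
\]
The components of $w$ are hyperboloid coordinates, so
\begin{align*}
f\Hess f(m,m)&=\delta\bigl(|dw(m)|^2+|w|^2\bigr)-\frac{\delta^2}{f^2}\bigl(w\cdot dw(m)\bigr)^2\\
&\ge\delta\bigl(f^{-2}|dw(m)|^2+|w|^2\bigr).
\end{align*}
Over $C$, therefore, $-K$ is at least a positive multiple of $\sin^2\alpha+|dw(m)|^2+|w|^2$. The distance from the plane to $Z$ is at most a constant times $|\sin\alpha|+|dw(m)|+|w|$. Hence $-K\ge k\,d(\cdot,Z)^2$ over $C$, with $k>0$ independent of $(\beta,\delta)\in\Pi$. Metrics that are $C^4$-close have $C^2$-close curvature functions, so (1) follows from Lemma~\ref{lem:taylor}.

(2) Let $\Sigma=\partial\Omega\times S^1$, and consider the function $\II_g(X,X)/g(X,X)$ on the bundle of lines tangent to $\Sigma$. Let $Z'$ consist of the lines $\R\partial_\sigma$ at the points of $\Sigma\cap P$.

Let $g$ be admissible. Along $\Sigma\cap P$ the outward normal of $\Sigma$ is fixed by $\iota$, and so it is tangent to $P$. Thus on $T(\Sigma\cap P)$ the form $\II_g$ is the second fundamental form of $(\partial\Omega\cap Y)\times S^1$ in the product $g_Y'+d\sigma^2$, which has $\partial_\sigma$ in its kernel. Using $\iota$-invariance as before, we see that our function and its differential vanish on $Z'$.

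For the warped product, take $X=\cos\alpha\,e+\sin\alpha\,n$ with $n$ a unit vector tangent to $\partial\Omega$. Then
\[
\II(X,X)=\sin^2\alpha\;\II_{\partial\Omega}(n,n)+\cos^2\alpha\;\frac{df(\nu)}{f}.
\]
The normal $\nu$ is a combination of $\partial_r$ and $\partial_\zeta$ with $dr(\nu)>0$. Since $\partial_\zeta|w|^2=0$ and $\partial_r|w|^2=2|w|^2\coth r$, we have $f\,df(\nu)=\delta|w|^2\,dr(\nu)\coth r$. By Lemma~\ref{lem:omega}, over $C$ the value $\II(X,X)$ is at least a positive multiple of $\sin^2\alpha+|w|^2$, and hence of $d(\R X,Z')^2$, uniformly in $(\beta,\delta)\in\Pi$. Now apply Lemma~\ref{lem:taylor} again.
\end{proof}

\section{Joining the singular directions}\label{sec:joining}

We first find copies of the models far out in $J$. Fix $i\in\{1,2,3\}$, let $j<k$ be the other two indices, and fix $x_*\in V$. Let $e_i\in V$ be the vector with $Q_0(e_i,z_i)=0$ and $\lambda_i(e_i)=1$. Write $\mathrm{Rot}_\vartheta$ for the rotation of $\R^2$ through $\vartheta$. For large $T$, send $(p,q,w,\sigma)$ to the point $(y;x)\in\HH^3\times V$ given by
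\begin{equation}\label{eq:chart}
\begin{gathered}
y_0=\tfrac12e^{T+p}\sqrt{1+|w|^2},\qquad
y_i=\sqrt{\tfrac14e^{2(T+p)}-1}\;\sqrt{1+|w|^2},\\
(y_j,y_k)=\mathrm{Rot}_{\beta_i\sigma}\,w,\qquad x=x_*+2e^{-T}q\,e_i+\sigma z_i .
\end{gathered}
\end{equation}
By \eqref{eq:beta}, adding $1$ to $\sigma$ has the same effect as applying $z_i$. So \eqref{eq:chart} defines a map to $J$ from any given compact part of $\cU$, once $T$ is large. We use four of these maps, those with
\[
(i,x_*)=(1,0),\quad(2,0),\quad(3,0),\quad(3,a/2),
\]
and we call them the \emph{charts}. The \emph{type} of a chart is its index $i$.

\begin{lemma}\label{lem:charts}
Let $D\subset\HH^4$ be a closed ball centred on $\gamma$. For large $T$ the four charts embed $D\times S^1$ in $J$, with disjoint images. The pull-back of $g_J$ by a chart of type $i$ is admissible, and it converges in $C^\infty$ on $D\times S^1$ to $g_{\beta_i,\delta_i}$ as $T\to\infty$.
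\end{lemma}

\begin{proof}
Formula \eqref{eq:chart} embeds $D\times\R$ in $\HH^3\times V$. Suppose that $l\in L$ takes one point of the image to another. Then $\lambda_i(l)=O(e^{-T})$ and $\lambda_i(l)\in\kappa\Z$, so $\lambda_i(l)=0$ for large $T$. Thus $l$ lies in $\Z a$, $\Z b$ or $\Z c$, according as $i$ is $1$, $2$ or $3$. In the last case $l$ must preserve the sign of $y_3$, so it is an even multiple of $c$. In every case $l\in\Z z_i$, and the chart is an embedding.

The functions $|y_1|,|y_2|,|y_3|$ are defined on $J$. On a chart of type $i$, the function $|y_i|$ tends to infinity with $T$ and the other two stay bounded. This separates charts of different types. The two charts of type $3$ are separated by $\lambda_3(x)\in\R/\kappa\Z$, which is close to $0$ on one and to $\kappa/2$ on the other.

Direct substitution gives
\begin{align*}
g_{\HH^3}&=d\rho^2+\sinh^2\!\rho\,(d\theta+\beta_i\,d\sigma)^2+\cosh^2\!\rho\;\frac{dp^2}{1-4e^{-2(T+p)}},\\
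y_i^2\lambda_i^2&=\cosh^2\!\rho\,\bigl(e^{2p}-4e^{-2T}\bigr)\,dq^2,\\
Q_0&=d\sigma^2+4e^{-2T}Q_0(e_i,e_i)\,dq^2,\\
y_j^2\lambda_j^2+y_k^2\lambda_k^2&=\delta_i\sinh^2\!\rho\;d\sigma^2+O(e^{-T}).
\end{align*}
In the last line we used \eqref{eq:delta}. Its error term is homogeneous quadratic in $w$, and it is $O(e^{-T})$ with all derivatives. Adding the four lines proves both admissibility and convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:domain}]
\emph{Step 1: making the models exact.}
Choose concentric closed balls $D_0\subset D_1\subset D_2$ in $\HH^4$, centred on $\gamma$ and of increasing radii, such that the interior of $D_0$ contains the compact set
\[
\bigl(\cH\cup\Omega\cup\{\sinh r\le2\}\bigr)\cap\{-1\le\zeta\le3\}.
\]
Let $\psi:\HH^4\to[0,1]$ be a smooth radial function that equals $1$ on $D_0$ and is supported in the interior of $D_1$. Apply Lemma~\ref{lem:charts} to $D_2$. In each chart, of type $i$ say, replace $g_J$ by
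\[
\psi\,g_{\beta_i,\delta_i}+(1-\psi)\,g_J .
\]
This defines a new metric $g'$ on $J$. In each chart $g'$ is admissible, since $\psi$ is $\iota$-invariant and independent of $\sigma$, and it converges to $g_{\beta_i,\delta_i}$ as $T\to\infty$. Fix $T$ so large that Proposition~\ref{prop:stable} applies with $C=D_1\times S^1$ and $C'=D_2\times S^1$. Together with Proposition~\ref{prop:junction}, it shows that $g'$ has $K\le0$ on all of $J$.

\emph{Step 2: drawing out four spouts.}
The set $N_J=\{y_0\le e^T/2\}\subset J$ is a $3$-ball bundle over the torus $V/L$. By \eqref{eq:chart} it meets each chart exactly in $(\cH\cap D_2)\times S^1$. In each chart replace $\cH$ by $\Omega\cap\{\zeta\le2\}$. These two sets differ only inside $D_0$, so we obtain a compact manifold with corners $N_0\subset J$.

The boundary of $N_0$ contains four \emph{mouths} $\{\zeta=2,\ \sinh r\le1\}\times S^1$. The rest of the boundary is convex for $g'$. Indeed, inside a copy of $D_1\times S^1$ it is part of $\partial\Omega\times S^1$, and Proposition~\ref{prop:stable}(2) applies. Elsewhere $g'=g_J$, and the boundary is a level set of the convex function $y_0$.

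\emph{Step 3: the tubes.}
For $i=1,2$ choose a smooth path $(\beta,\delta):\R\to\Pi$ that equals $(\beta_3,\delta_3)$ on $(-\infty,-1/2]$ and equals $(\beta_i,\delta_i)$ on $[1/2,\infty)$. The coordinate $\zeta$ depends only on the point of $Y$. So for $\Lambda>0$ we get an admissible metric $g_i$ on $\cU$ by putting $\beta(\zeta/\Lambda)$ and $\delta(\zeta/\Lambda)$ into \eqref{eq:model}.

The isometries $\zeta\mapsto\pm\zeta+\mathrm{const}$ of $\HH^4$ that fix $X_2$ and $w$ preserve $\iota$ and every metric $g_{\beta,\delta}$ with constant parameters. Translate any given value $\zeta_0$ to $0$. On a fixed compact neighbourhood of $\{|\zeta|\le1,\ \sinh r\le2\}\times S^1$, the metric $g_i$ is then within $O(1/\Lambda)$ in $C^4$ of the model with the constant parameters $\beta(\zeta_0/\Lambda)$ and $\delta(\zeta_0/\Lambda)$. This estimate is uniform in $\zeta_0$. It is equally valid if we translate $\zeta_0$ to $3$, near which $\Omega$ is the tube $\{\sinh r\le1\}$.

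By Proposition~\ref{prop:stable} we can therefore fix $\Lambda$ such that $g_i$ has $K\le0$ on $\{\sinh r\le2\}\times S^1$, and $\{\sinh r\le1\}\times S^1$ has convex boundary. Let
\[
N_i=\{|\zeta|\le\Lambda,\ \sinh r\le1\}\times S^1,\quad\text{with the metric } g_i .
\]

\emph{Step 4: gluing.}
For $i=1,2$, glue the end $\zeta=-\Lambda$ of $N_i$ to the mouth in the $i$-th chart of type $3$, using $\zeta\mapsto\zeta+\Lambda+2$. Glue the end $\zeta=\Lambda$ to the mouth in the chart of type $i$, using $\zeta\mapsto\Lambda+2-\zeta$. Near each seam, both metrics are restrictions of one model with constant parameters, and the two pieces lie on opposite sides of the seam in the tube $\{\sinh r\le1\}\times S^1$.

Hence $N=N_0\cup N_1\cup N_2$ is a compact Riemannian manifold with $K\le0$ and smooth convex boundary. The metrics on the pieces are defined, and have $K\le0$, slightly beyond the convex boundary, and there too they agree near the seams. So $N$ is a convex domain.

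\emph{Step 5: fundamental groups.}
Cut $N$ along the four copies of $(\Omega\cap\{\zeta=-1\})\times S^1$. One piece is $N_J$ with four caps removed. It is a deformation retract of $N_J$, so its fundamental group is $L$. Each of the other two pieces is the product of a $3$-ball, a circle and an interval. In a chart of type $i$ the circle factor represents $z_i\in L$, and our gluings preserve $\sigma$. By van Kampen's theorem, $\pi_1(N)$ is obtained from $L$ by adding two stable letters that conjugate $z_3=2c$ to $z_1=a$ and to $z_2=b$. Thus $\pi_1(N)\cong W$.

The $4$-manifold $\partial N_J$ is a $2$-sphere bundle over the torus, so it also has fundamental group $L$. We obtain $\partial N$ from it by deleting tubular neighbourhoods of four circles, which does not change the fundamental group, and attaching two copies of $S^2\times S^1\times[0,1]$. So $\partial N$ is connected. Its inclusion in $N$ induces isomorphisms on the vertex and edge groups of the two decompositions, and hence on $\pi_1$.
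\end{proof}

\begin{rem}
The character $\chi$ does not extend to $W$, since $a$ is conjugate to a square. We need $\chi(c)=-1$ so that the circle in a chart of type $3$ represents $2c$ rather than $c$. This forces one of $a$ and $b$ to have non-trivial normal holonomy, and the half turn in the tube $N_1$ absorbs the discrepancy.
\end{rem}

\section{Closing up a convex domain}\label{sec:closing}

Let $N$ be any convex domain with connected boundary $B$, and let $g$ be the ambient metric. For small $\eta>0$ the normal exponential map gives an outer collar $[0,\eta]\times B$, on which $g=dh^2+g_h$. Since $K\le0$ and $B$ is convex, Riccati comparison shows that the level sets of $h$ are convex. Thus $\Hess h\ge0$ on the collar.

Choose a smooth function $\varphi:[0,\eta)\to[0,\infty)$ that vanishes near $0$, such that $\varphi'$ is non-decreasing and equals $1/(\eta-h)$ near $\eta$. Put
\[
\widehat N=N\cup\bigl([0,\eta)\times B\bigr),
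\]
and let $u:\widehat N\to[0,\infty)$ be $\varphi(h)$ on the collar and $0$ on $N$. Then $u$ is smooth, proper and convex.

\begin{lemma}\label{lem:dimension}
For every $n\ge5$ there is an $n$-dimensional convex domain $N$ with connected boundary such that $\pi_1(N)\cong W$ and $\pi_1(\partial N)\to\pi_1(N)$ is an isomorphism.
\end{lemma}

\begin{proof}
The case $n=5$ is Theorem~\ref{thm:domain}. Given $N$ in dimension $n$, consider the subset $\{u+z^2\le1\}$ of the Riemannian product $\widehat N\times\R$. The function $u+z^2$ is proper and convex, and its minimum is $0$. So $1$ is a regular value and the subset is a convex domain. It deformation retracts to $\{u\le1\}\cong N$, and its boundary is homeomorphic to the double of $N$. By van Kampen's theorem the double has fundamental group $W*_WW=W$, as required.
\end{proof}

\begin{prop}\label{prop:closing}
Let $N$ be a convex domain of dimension $n\ge5$ with connected boundary $B$, and suppose that $\pi_1(B)$ has trivial Whitehead group. Then $\pi_1(N)$ embeds in the fundamental group of a closed connected Riemannian $n$-manifold that has $K\le0$ everywhere and $K<0$ on a non-empty open set.
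\end{prop}

\begin{proof}
If $X,X'$ are $g$-orthonormal, the curvature $\widetilde K$ of the metric $e^{2u}g$ on $\widehat N$ satisfies
\begin{align*}
e^{2u}\widetilde K(X,X')={}&K(X,X')-\Hess u(X,X)-\Hess u(X',X')\\
&+du(X)^2+du(X')^2-|du|^2 .
\end{align*}
Hence $\widetilde K\le0$. Put $\tau=-\log(\eta-h)$. After multiplying $e^{2u}g$ by a constant, we may assume that for large $\tau$ it equals
\[
d\tau^2+e^{2\tau}g_{\eta-e^{-\tau}} .
\]

Let $\psi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For large $R$, replace the metric on $\{\tau\ge R\}$ by
\[
d\tau^2+e^{2\tau}g_{\eta-\psi(\tau-R)e^{-\tau}} .
\]
Near a point with $\tau=\tau_0\ge R$, shift $\tau$ by $\tau_0$ and stretch $g_\eta$-normal coordinates on $B$ by the factor $e^{\tau_0}$. As $R\to\infty$, the new metric converges in $C^2$ in these coordinates to the hyperbolic metric $d\tau^2+e^{2\tau}|dx|^2$, uniformly in the point. So for large $R$ it has $K<0$ on $\{\tau\ge R\}$. We now have a metric with $K\le0$ on $\widehat N$ that equals $d\tau^2+e^{2\tau}g_\eta$ for $\tau\ge R+1$.

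The manifold $B$ bounds $N$. So Theorem~\ref{thm:ontaneda}, applied to $(B,g_\eta)$, provides a negatively curved manifold $X$ and a number $R'\ge R+2$. Delete $\{\tau>R'\}$ from $\widehat N$ and attach $X$ in its place. The two metrics are given by the same formula near the seam. The result is a closed Riemannian manifold $M$ with $K\le0$, and with $K<0$ on $X$.

For small $h_0>0$ the set $N\cup\{h\le h_0\}$ is locally convex in $M$. Indeed, near its boundary the metric is a constant multiple of $g$, and $h$ is convex there. A local isometry between compact non-positively curved length spaces is injective on fundamental groups \cite[II.4.14]{BH}. Hence $\pi_1(N)$ embeds in $\pi_1(M)$.
\end{proof}

\section{Finite quotients}\label{sec:rf}

We return to multiplicative notation, with $c=ab$. The next proposition is due to Wise \cite{Wise}. We include a proof for completeness.

\begin{prop}\label{prop:wise}
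The element $x=[s^{-1}bs,\,c]$ of $W$ is non-trivial, but its image in every finite quotient of $W$ is trivial.
\end{prop}

\begin{proof}
We have $x=s^{-1}bs\,c\,s^{-1}b^{-1}s\,c^{-1}$. Since $b\notin\langle a\rangle$ and $c\notin\langle c^2\rangle$, Britton's lemma \cite[Section IV.2]{LS} shows that $x\ne1$.

Now work in a finite quotient. The conjugate elements $a$, $b$ and $c^2$ have the same order $m$. As $a$ and $b$ commute, $c^m=1$. So the order of $c$ is no greater than that of $c^2$, and therefore $c$ is a power of $c^2$. The element $s^{-1}bs$ commutes with $s^{-1}as=c^2$, and hence with $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N$ be the $n$-dimensional convex domain from Lemma~\ref{lem:dimension}. The group $\pi_1(\partial N)\cong W$ is torsion-free, being an HNN-extension of $\Z^2$. It acts properly and cocompactly on a finite-dimensional \cat{} space, for example the universal cover of the locally convex set $\{u\le1\}$ with the metric $g$. So its Whitehead group is trivial by \cite{BL}.

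Proposition~\ref{prop:closing} now gives a closed $n$-manifold $M$ with the required curvature properties and with $W\le\pi_1(M)$. By Proposition~\ref{prop:wise}, the non-trivial element $x$ dies in every finite quotient of $\pi_1(M)$.
\end{proof}

\section{Final remarks and open questions}\label{sec:questions}

Our construction uses a $2$-torus and one normal direction for each of $a$, $b$ and $2c$, which is why it begins in dimension five. There are no examples in dimension at most three, so one case remains.

\begin{question}
Is the fundamental group of every closed Riemannian $4$-manifold of non-positive sectional curvature residually finite?
\end{question}

The flat torus is essential to Proposition~\ref{prop:wise}, so the method says nothing about strictly negative curvature. It also relies on cut-off functions.

\begin{question}
Is there a manifold as in Theorem~\ref{thm:main} whose metric is real analytic?
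\end{question}

Finally, we have only shown that some element is invisible in finite quotients.

\begin{question}
Is there a closed Riemannian manifold of non-positive sectional curvature and positive dimension that has no non-trivial connected finite cover?
\end{question}

\begin{thebibliography}{99}

\bibitem{And} M.T. Anderson, Metrics of negative curvature on vector bundles. \emph{Proc. Amer. Math. Soc.} \textbf{99} (1987), 357--363.

\bibitem{BL} A. Bartels, W. L\"uck, The Borel conjecture for hyperbolic and \cat{}-groups. \emph{Ann. of Math. (2)} \textbf{175} (2012), 631--689.

\bibitem{Bel} I. Belegradek, An assortment of negatively curved ends. \emph{J. Topol. Anal.} \textbf{5} (2013), 439--449.

\bibitem{BO} R.L. Bishop, B. O'Neill, Manifolds of negative curvature. \emph{Trans. Amer. Math. Soc.} \textbf{145} (1969), 1--49.

\bibitem{BH} M.R. Bridson, A. Haefliger, Metric spaces of non-positive curvature. \emph{Springer-Verlag, Berlin}, 1999.

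\bibitem{BM} M. Burger, S. Mozes, Lattices in product of trees. \emph{Publ. Math. IH\'ES} \textbf{92} (2000), 151--194.

\bibitem{CD} R. Charney, M.W. Davis, Strict hyperbolization. \emph{Topology} \textbf{34} (1995), 329--350.

\bibitem{DJL} M.W. Davis, T. Januszkiewicz, J.-F. Lafont, $4$-dimensional locally \cat{}-manifolds with no Riemannian smoothings. \emph{Duke Math. J.} \textbf{161} (2012), 1--28.

\bibitem{Eb} P. Eberlein, Euclidean de Rham factor of a lattice of nonpositive curvature. \emph{J. Differential Geom.} \textbf{18} (1983), 209--220.

\bibitem{Hem} J. Hempel, Residual finiteness for $3$-manifolds. In: Combinatorial group theory and topology, Ann. of Math. Stud. 111, \emph{Princeton Univ. Press}, 1987, 379--396.

\bibitem{Hu} B. Hu, Retractions of closed manifolds with nonpositive curvature. In: Geometric group theory (Columbus, OH, 1992), \emph{de Gruyter, Berlin}, 1995, 135--147.

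\bibitem{LR} J.-F. Lafont, L. Ruffoni, Special cubulation of strict hyperbolization. \emph{Invent. Math.} \textbf{236} (2024), 925--997.

\bibitem{LM} I.J. Leary, A. Minasyan, Commensurating HNN extensions: nonpositive curvature and biautomaticity. \emph{Geom. Topol.} \textbf{25} (2021), 1819--1860.

\bibitem{LS} R.C. Lyndon, P.E. Schupp, Combinatorial group theory. \emph{Springer-Verlag, Berlin}, 1977.

\bibitem{Mal} A. Malcev, On isomorphic matrix representations of infinite groups. \emph{Mat. Sbornik} \textbf{8 (50)} (1940), 405--422.

\bibitem{Mess} G. Mess, Examples of Poincar\'e duality groups. \emph{Proc. Amer. Math. Soc.} \textbf{110} (1990), 1145--1146.

\bibitem{On} P. Ontaneda, Riemannian hyperbolization. \emph{Publ. Math. IH\'ES} \textbf{131} (2020), 1--72.

\bibitem{OAI} OpenAI, A torsion-free hyperbolic group that is not residually finite. Preprint (2026). \texttt{github.com/openai/math}

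\bibitem{Wise} D.T. Wise, A non-Hopfian automatic group. \emph{J. Algebra} \textbf{180} (1996), 845--847.

\end{thebibliography}

\end{document}
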